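\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{te}{Theorem}[section]
\newtheorem{lem}[te]{Lemma}
\newtheorem{pr}[te]{Proposition}
\newtheorem{de}[te]{Definition}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}\def\C{{\mathbb C}}\def\E{{\mathbb E}}\def\P{{\mathbb P}}
\def\bF{{\mathbf F}}\def\bH{{\mathbf H}}\def\Hc{{\mathcal H}}\def\Ec{{\mathcal E}}
\def\Bs{{\mathsf B}}\def\g{{\mathfrak g}}\def\af{{\mathfrak a}}\def\bfr{{\mathfrak b}}
\def\la{\langle}\def\ra{\rangle}\def\les{\lessapprox}

\begin{document}
\title{Small cap mean values at the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We replace the upper bound in the small cap conjecture of Demeter, Guth and Wang with an asymptotic formula. The formula holds in every degree $n\ge3$, for every even moment, and for every thickness $N^{-\beta}$ with $0<\beta\le n-1$. It includes the critical exponent, where the diagonal and the major arcs have the same order of magnitude and the integral is asymptotic to their sum. The proof combines a large value estimate, obtained from decoupling, with a rigidity theorem for stationary random fields with spectrum on the moment curve.
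\end{abstract}
\maketitle

\section{A brief overview of upper bounds and asymptotic formulas}

Throughout the paper $n\ge3$, and
$$S(x)=\sum_{k=1}^Ne(kx_1+\dots+k^nx_n),\qquad K=\frac{n(n+1)}2,\qquad K'=\frac{n(n-1)}2.$$
We write $\gamma(t)=(t,\dots,t^n)$.

Two mechanisms contribute to an integral of $|S|^{2s}$. At a typical point, $S$ should resemble a sum of $N$ independent random variables. This predicts a contribution of $s!N^s$ times the volume of the domain. Near rational points with small denominator, $S$ has size comparable to $N$. These major arcs contribute a multiple of $N^{2s-K}$. The value of $s$ at which the two have the same order is the \emph{critical exponent}.

Decoupling bounds the integral by the sum of the two contributions, with an $N^\epsilon$ loss. Above the critical exponent, the circle method can often turn such a bound into an asymptotic formula. At the critical exponent the minor arcs are no longer an error term, and their contribution has to be evaluated. We do this when $x_n$ is confined to a short interval.

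\section{The small cap conjecture and its asymptotic form}

Let
$$I_{s,\beta}(N)=\int_{[0,1]^{n-1}\times[0,N^{-\beta}]}|S(x)|^{2s}dx,\qquad s_c=K-\beta.$$
Demeter, Guth and Wang \cite{DGW} conjectured that for $0\le\beta\le n-1$
\begin{equation}\label{dgw}
I_{s,\beta}(N)\lesssim_\epsilon N^\epsilon(N^{s-\beta}+N^{2s-K}).
\end{equation}
The critical exponent is $s_c$. The case $\beta=0$ is Vinogradov's Mean Value Theorem \cite{W1,BDG,W2}, and the case $n=3$, $\beta=2$ goes back to Bombieri and Iwaniec \cite{BI}. For $n=3$, the range $\beta\le\frac32$ was proved in \cite{DGW} and the full range by Guth and Maldague \cite{GM}. Jeong and Oh \cite{JO} have recently proved \eqref{dgw} for all $n\ge4$.

It is natural to ask whether the two terms in \eqref{dgw}, with their expected constants, give the true size of the integral. Even below the critical exponent this is an old problem. Vaughan and Wooley \cite{VW} proved that $I_{s,0}(N)\sim s!N^s$ for $s=n+1$; see \cite{W3} for a discussion of larger $s$.

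There are two obstacles at $s=s_c$. First, \eqref{dgw} allows each dyadic amplitude between $N^{1/2}$ and $N$ to contribute as much as the main terms. Second, no upper bound can identify the constant $s!$. Both obstacles are real in degree two. There the critical moment has order $N^3\log N$ \cite{BB}, and the limiting distribution of the normalized sum is not Gaussian \cite{Ma}. A proof must therefore use a property of the moment curve that the parabola lacks.

\section{The new results and how they are proved}

For $s\ge K'+1$ let
$$\mathfrak S_s=\sum_{q\ge1}\ \sum_{\substack{a_1,\dots,a_{n-1}\bmod q\\(a_1,\dots,a_{n-1},q)=1}}\Big|\frac1q\sum_{k=1}^qe\Big(\frac{a_1k+\dots+a_{n-1}k^{n-1}}q\Big)\Big|^{2s},$$
$$\mathfrak J_s=\int_{\R^{n-1}\times[0,\infty)}\Big|\int_0^1e(y\cdot\gamma(t))dt\Big|^{2s}dy.$$
The series converges for $2s>\max(K'+2,6)$ and the integral for $2s>K+1$, see \cite{ACK}. Both conditions hold here. Note that the series has degree $n-1$, while the integral has degree $n$.

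\begin{te}\label{main}
Let $0<\beta\le n-1$ and let $s$ be a positive integer. As $N\to\infty$,
$$I_{s,\beta}(N)=(1+o(1))\begin{cases}s!\,N^{s-\beta},&s<s_c,\\ (s!+\mathfrak S_s\mathfrak J_s)\,N^{s-\beta},&s=s_c,\\ \mathfrak S_s\mathfrak J_s\,N^{2s-K},&s>s_c.\end{cases}$$
\end{te}

The main point is the middle line, which applies for $\beta=1,\dots,n-1$. For example, the eighth moment of Bombieri and Iwaniec is $(24+\mathfrak S_4\mathfrak J_4+o(1))N^2$. We obtain no rate of convergence, and we do not reach the critical exponent when $\beta=0$.

The first obstacle is removed by the following estimate. Its first term has no loss in $N$. Its second term saves a power of $N$ over \eqref{dgw} at all intermediate amplitudes.

\begin{te}\label{large}
Let $F=N^{-1/2}\sum_{k\le N}a_ke(x\cdot\gamma(k))$ with $|a_k|\le1$. Let $N^{1/2}\le R\le N^n$, and let $x$ be uniformly distributed in $[0,1]^{n-1}\times H$, where $H$ is an interval of length $RN^{-n}$. Then for $1\le\lambda\le N^{1/2}$
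$$\P(|F|>\lambda)\lesssim_\epsilon\lambda^{-2K+\epsilon}+N^\epsilon R^{-1}\lambda^{-2K'}(N/\lambda^2)^{\frac n{n+1}}.$$
\end{te}

For the second obstacle we pass to the limit $N\to\infty$. A \emph{system} is a standard probability space with a measure preserving action $(T_y)_{y\in\R^n}$.

\begin{de}
A \emph{wave} on an ergodic system is a function $H\in L^4$ such that
$$\la H\circ T_y,H\ra=\int_0^1e(y\cdot\gamma(\xi))|H(\xi)|^2d\xi$$
for some integrable function $|H(\xi)|^2$, called its spectral density.
\end{de}

\begin{te}\label{rigid}
Let $m=2r<3(n-1)^2$ and $p>m$. Let $H_1,\dots,H_m\in L^p$ be waves on an ergodic system, with bounded spectral densities supported on pairwise disjoint closed intervals. Then
$$\E\,H_1\cdots H_r\overline{H_{r+1}\cdots H_m}=0.$$
\end{te}

Since $2K\le3(n-1)^2$, this covers all even $m<2K$.

We now describe the methods. Theorem \ref{large} is deduced from the decoupling theorem of \cite{BDG}, without using \eqref{dgw}. As in the treatment of the parabola in \cite{DGW}, we combine refined decoupling, multilinear restriction and an incidence estimate. We use the high-low method of \cite{GSW}, and the cone enters as in \cite{GM}.

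Theorem \ref{rigid} is in the spirit of the theorem of Foia\c s and Str\u atil\u a \cite{FS}, that ergodic processes with continuous spectrum on a Kronecker set are Gaussian. If it fails, a variational problem produces an extremal field whose symmetries form a Lie group $G$. We count the patterns that this field displays on a ball of radius $R$. Two patterns that agree on a large ball can only drift apart polynomially, along $G$. This is an analog of Ratner's shearing argument \cite{Ra}, and it gives an upper bound $R^{d_+}$. On the other hand, symmetries that vanish to high order at a point of the curve can be recognized one scale at a time. This gives a lower bound $R^{d_-}$. For $n\ge3$ we will find that $d_+<d_-$.

Sections \ref{s4} and \ref{s5} prove Theorem \ref{large}. Section \ref{s6} deduces Theorem \ref{main}, and the last three sections prove Theorem \ref{rigid}.

\section{A refined decoupling with weights}\label{s4}

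We use the coordinates $y=(Nx_1,\dots,N^nx_n)$. Functions in this section are bounded, and periodic in $y_j$ with period $N^j$ for $j<n$. Given $R>0$, we let $\E$ denote the average over these periods, and over $y_n$ with probability density proportional to $(1+|y_n-y_*|/R)^{-2}$. Here $y_*$ is arbitrary.

For a dyadic interval $\tau\subset[0,1]$ with length $\delta$ and left endpoint $t$, let
$$P_\tau=\{y:|y\cdot\gamma^{(j)}(t)|\le\delta^{-j},\ 1\le j\le n\},\qquad P_\tau^*=\Big\{\sum_ja_j\gamma^{(j)}(t):|a_j|\le\delta^j\Big\}.$$
A weight $m$ is \emph{tempered} on a symmetric convex body $P$ if $m(y+z)\lesssim(1+|z|_P)^Cm(y)$.

We recall the theorem of \cite{BDG}. Let $f_J$ have spectrum in the $M^{-d}$-neighborhood of the arc of $(t,\dots,t^d)$ above $J$, where the intervals $J$ have length $1/M$ and partition $[0,1]$. Then for $q\ge1$
\begin{equation}\label{bdg}
\Big\|\sum f_J\Big\|_{2q}^{2q}\lesssim_\epsilon M^\epsilon\big(1+M^{q-d(d+1)/2}\big)\Big(\sum\|f_J\|_{2q}^2\Big)^q.
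\end{equation}
The same holds with additional variables, and locally on balls of radius $M^d$, with weights of any fixed polynomial decay.

The next lemma is a form of the refined decoupling of \cite{GIOW,DGW}. Related weighted formulations appear in \cite{CLPY,Lo}.

\begin{lem}\label{ref}
For each $\tau$ of length $\delta$ let $m_\tau$ be tempered on $P_\tau$. Let $0<\kappa\le1$. Assume one of the following.
\begin{enumerate}
\item[(a)] $q=K$, and each $f_\tau$ has spectrum in $\gamma(\tau)$.
\item[(b)] $q=K'$, and each $f_\tau$ has spectrum in $P_\tau^*\cap\{|\zeta_1|\ge\kappa\delta\}$.
\end{enumerate}
Then
$$\E\frac{|\sum f_\tau|^{2q}}{(\sum m_\tau)^{q-1}}\lesssim_\epsilon\kappa^{-C}\delta^{-\epsilon}\Big(1+\frac1{\delta^nR}\Big)\sum_\tau\E\frac{|f_\tau|^{2q}}{m_\tau^{q-1}}.$$
\end{lem}

\begin{proof}
Let $M\sim\delta^{-\epsilon}$ be dyadic. We may lose $(M/\kappa)^{O(1)}$ a bounded number of times. Replacing $m_\tau(y)$ with $\sup_zm_\tau(y+z)(1+|z|_{AP_\tau})^{-C}$, we may thus assume that $m_\tau$ is tempered on $AP_\tau$, where $A$ is a large fixed power of $M/\kappa$. Write $f_I$ and $m_I$ for the sums over $\tau\subset I$.

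Let $I$ have length $\sigma$, and let $J$ range over its $M$ children. Suppose that $f_I$ decouples into the $f_J$, with constant $D$ in place of the one in \eqref{bdg}, on translates of a box $Q\subset CAP_\tau$ whose extent in $y_n$ is $O(R)$. On the translate centered at $c$, H\"older's inequality gives
$$\frac{\|f_I\|_{L^{2q}(w_{c+Q})}^{2q}}{m_I(c)^{q-1}}\le D\sum_J\frac{\|f_J\|_{L^{2q}(w_{c+Q})}^{2q}}{m_J(c)^{q-1}}.$$
We average over $c$ and use temperedness to get
$$\E\,|f_I|^{2q}m_I^{1-q}\lesssim D\sum_J\E\,|f_J|^{2q}m_J^{1-q}.$$
We iterate this $O(1/\epsilon)$ times. It remains to identify $D$.

In case (a), rescale $I$ to $[0,1]$. If $(M/\sigma)^n\le R$, use \eqref{bdg} with $d=n$ and $Q=M^nP_I$. This gives $D\lesssim M^\epsilon$. Otherwise freeze $y_n$ and use $d=n-1$, which gives $D\lesssim M^{n+\epsilon}$. The product of these constants is acceptable.

In case (b) we follow Pramanik and Seeger \cite{PS}. By one partition of unity in $\zeta_1$ we may assume that $\zeta_1=\rho(1+O(M^{-n}))$, where $\kappa\delta\lesssim|\rho|\lesssim\delta$. Expand a frequency of $f_\tau$ in the basis $\gamma^{(j)}$ at the left endpoint of $I$, and divide the $j$th coordinate by $\rho\sigma^{j-1}$. The result is
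$$\frac{u^{j-1}}{(j-1)!}+O\Big(M^{-n}+\frac\delta{\kappa\sigma}\Big),$$
where $u\in[0,1]$ is the position of $\tau$ in $I$. So while $\sigma\ge M^n\delta/\kappa$, inequality \eqref{bdg} applies with $d=n-1$ and $Q=M^{n-1}\sigma|\rho|^{-1}P_I$. It gives $D\lesssim M^\epsilon$ if $(M/\sigma)^{n-1}\le|\rho|R$. Otherwise freeze $y_n$ and use $d=n-2$, which gives $D\lesssim M^{n-1+\epsilon}$. The last $M^n/\kappa$ pieces are separated by H\"older's inequality. The product is again acceptable.
\end{proof}

\section{Proof of Theorem \ref{large}}\label{s5}

We may assume that $N$ is a power of two, and we may use the probability measure from Section \ref{s4}. Let $F_\tau$ be the part of $F$ with $k/N\in\tau$. Let $w_\tau$ be a probability density with spectrum in $P_\tau^*$, comparable to $|P_\tau|^{-1}(1+|y|_{P_\tau})^{-2K}$. Put
$$m_\tau=|F_\tau|^2*w_\tau,\qquad m_\delta=\sum_{|\tau|=\delta}m_\tau.$$
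Then $m_\tau$ is tempered on $P_\tau$ and $|F_\tau|^2\lesssim m_\tau$.

\subsection{Small amplitudes}
The mean of $m_\delta$ over $(y_1,y_2)$ is at most $1$. Its variance is $O(\delta)$, since a nonzero pair $(k-k',k^2-k'^2)$ determines $k$ and $k'$. Thus Lemma \ref{ref}(a) gives, when $\delta^nR\gtrsim1$,
$$\P(|F|>\lambda)\le\P(m_\delta>2)+\P(|F|>\lambda,\ m_\delta\le2)\lesssim\delta+\delta^{-\epsilon}\lambda^{-2K}.$$
Taking $\delta\sim\lambda^{-2K}$ proves the theorem for $\lambda\le R^{1/(2Kn)}$. For larger $\lambda$ we may lose $N^{O(\epsilon)}$ in both terms. We write $\les$ for inequalities with such a loss.

\subsection{A broad-narrow reduction}
Let $M\sim N^\epsilon$ be dyadic. Suppose $|F_I|>\lambda$. Then either one of the $M$ children of $I$ has $|F_J|>\lambda/(4n)$, or $n$ pairwise non-adjacent children have $|F_J|>\lambda/(2M)$. In the second case call $I$ broad. Iterating, we reach a broad interval with $|F_I|\gtrsim_\epsilon\lambda$. We will show, for all $0<R\le N^n$, that
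\begin{equation}\label{broad}
\P(|F|>\lambda,\ [0,1]\text{ is broad})\les\lambda^{-2K}+R^{-1}\lambda^{-2K'}(N/\lambda^2)^{\frac n{n+1}}.
\end{equation}
Rescaling an interval of length $\sigma$ replaces $(N,R,\lambda)$ with $(\sigma N,\sigma^nR,\sigma^{-1/2}\lambda)$. After summing over these intervals, the two terms are multiplied by $\sigma^{K-1}$ and $\sigma^{K'-n-1+2n/(n+1)}$. Both exponents are positive, so \eqref{broad} suffices.

\subsection{The high-low decomposition}
Let $\delta_0$ be the largest power of $1/M$ not exceeding $\min(R^{-1/n},1/M)$. Write $m_\tau=m_\tau^{lo}+m_\tau^{hi}$, using a smooth cutoff to $|\zeta_1|\le\delta/M$. Only equal or adjacent children of $\tau$ interact in $m_\tau^{lo}$. Hence
$$|m_\delta^{lo}|\lesssim m_{\delta/M},\qquad |m_\tau^{hi}|\les m_\tau.$$
Also $m_\delta\lesssim1$ for $\delta\le1/N$. So at each point either $m_{\delta_0}\lesssim_\epsilon1$, or there are dyadic $\delta\in[1/N,\delta_0]$ and $G\in[1,N]$ with
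\begin{equation}\label{high}
G\sim m_\delta\le2|m_\delta^{hi}|.
\end{equation}
By Lemma \ref{ref}(a), the first case contributes $\les(1+R^{-1})\lambda^{-2K}$, which is acceptable.

Fix $\delta$ and $G$, and let $U$ be the part of the event in \eqref{broad} where \eqref{high} holds. Put $T=G/(\delta\lambda^2)$. Vinogradov's theorem in degree $n-1$, applied for each $y_n$, gives
$$\E\,m_\tau^{K'}\les\delta^{K'},\qquad\E\,m_\tau^{K'+1}\les\delta^{K'+2}N.$$
We estimate $\P(U)$ in two ways.

First use Lemma \ref{ref}(a) with the weights $m_\tau^{n/(K-1)}$. On $U$ we have $(\sum m_\tau^{n/(K-1)})^{K-1}\lesssim\delta^{1-K'}G^n$. Therefore
\begin{equation}\label{first}
\P(U)\les\lambda^{-2K}\delta^{1-K'}G^n\frac1{\delta^nR}\sum_\tau\E\,m_\tau^{K'}\les R^{-1}\lambda^{-2K'}T^n.
\end{equation}

Next, Lemma \ref{ref}(b) gives
$$\E\,|m_\delta^{hi}|^{2K'}m_\delta^{1-K'}\les\delta^{K'-n+1}N/R.$$
Suppose that $R\ge1/\delta$. Since $m_\delta^{hi}$ has spectrum in a ball of radius $O(\delta)$ and $m_\delta$ is tempered, the $1/\delta$-cubes that meet $U$ have total probability $\les G^{-K'-1}\delta^{K'-n+1}N/R$. On each such cube, the classical $n$-linear $L^2$ restriction estimate for $\gamma$ shows that the average of $\prod_{i=1}^n|F_{J_i}|^2$ is $\les G^n$, for non-adjacent $J_i$. So $U$ occupies a fraction $\les(G/\lambda^2)^n$ of the cube, and
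\begin{equation}\label{second}
\P(U)\les R^{-1}\lambda^{-2K'}\,T^{-(K'-n+1)}N/\lambda^2.
\end{equation}
If $R<1/\delta$, the probability measure for $R$ is at most $O(1/(\delta R))$ times the one for $1/\delta$, and \eqref{second} follows again.

Since $K'-n+1\ge1$, the smaller of \eqref{first} and \eqref{second} proves \eqref{broad}. \qed

\section{Stationary waves and the proof of Theorem \ref{main}}\label{s6}

\subsection{The fourth moment}
Let $\Hc$ be the space of waves on an ergodic system, with the $L^2$ norm $\|\cdot\|$. Let $\Xi$ be the operator of multiplication by $\xi$ given by the spectral theorem. For smooth $\varphi$, the operator $\varphi(\Xi)$ is a convolution in $y_1$ with a Schwartz function, so it is bounded on every $L^p$.

\begin{lem}\label{wick}
The map $H\otimes\overline{H'}\mapsto H\overline{H'}-\la H,H'\ra$ is an isometry from $\Hc\otimes\overline\Hc$ into $L^2$.
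\end{lem}

\begin{proof}
Take waves $H_1,\dots,H_4$ and $\psi\in C_c^\infty(\R^n\setminus\{0\})$. Split $H_i=\sum_aH_{i,a}$ by a fine smooth partition of unity in $\xi$. The multiplier $\psi(D)$ kills $H_{1,a}\overline{H_{2,b}}$ unless $|a-b|\ge10$. For such $a,b$ we claim that
$$\la H_{1,a}\overline{H_{2,b}},H_{3,c}\overline{H_{4,d}}\ra=\la H_{1,a},H_{3,c}\ra\la H_{4,d},H_{2,b}\ra.$$
A nonzero difference $\gamma(\xi)-\gamma(\xi')$ determines $\xi$ and $\xi'$, so both sides vanish unless $|a-c|,|b-d|\le2$. In that case the spectra of $H_{1,a}\overline{H_{3,c}}$ and $H_{2,b}\overline{H_{4,d}}$ consist of chords with different slopes. They meet only at $0$, and the claim follows from ergodicity.

Apply the claim to translates of $H_1$ and $H_2$, integrate against $\check\psi$, and sum. Finally let $\psi$ increase to the indicator of $\R^n\setminus\{0\}$. The diagonal $\xi=\xi'$ is a null set.
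\end{proof}

In particular $\|H\|_4^4=2\|H\|^4$, so $\Hc$ is closed in $L^2$. Also, $H\otimes H'\mapsto HH'$ is isometric when $H$ and $H'$ range over waves supported on two disjoint intervals.

Write $H_\omega(y)=H(T_y\omega)$. For almost every $\omega$ this is a smooth function with spectrum on the curve. Fix a smooth probability density $\chi$ supported in the unit ball, and let $\la f,g\ra_R=\int f(Rz)\overline{g(Rz)}\chi(z)dz$. By the lemma,
\begin{equation}\label{var}
\E\,|\la H_\omega,H'_\omega\ra_R-\la H,H'\ra|^2=\iint|\widehat\chi(R\gamma(\xi)-R\gamma(\xi'))|^2|H(\xi)|^2|H'(\xi')|^2d\xi d\xi'.
\end{equation}

We will twice use the following observation. Let $F^{(j)}$ be random functions on $\R^n$ with spectrum in $\gamma(I)$ and uniformly bounded second moments. Their laws are tight in $C(\R^n)$. Suppose that for all smooth $\varphi$ and all $R\ge1$
\begin{equation}\label{flat}
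\limsup_j\E\Big(\|\varphi(\Xi)F^{(j)}\|_R^2-\int_I|\varphi|^2\Big)_+^2\lesssim_\varphi R^{-1}.
\end{equation}
This bound passes to any limit law. If the limit is stationary, the ergodic theorem shows that almost every ergodic component has spectral density at most $1_I$.

\subsection{Proof of Theorem \ref{main}}
Let $F=N^{-1/2}S$, with $x$ uniform in the domain of integration, so that $I_{s,\beta}(N)=N^{s-\beta}\E|F|^{2s}$. Theorem \ref{large} with $R=N^{n-\beta}$ gives
\begin{equation}\label{tail}
\lambda^{2s_c}\P(|F|>\lambda)\lesssim\lambda^{-2\beta+\epsilon}+N^\epsilon(\lambda^2/N)^{\frac1{n+1}}.
\end{equation}
Fix a small $c>0$, and let $F^\flat=F1_{|F|\le N^{1/2-c}}$. By \eqref{tail}, the variables $|F^\flat|^{2s_c}$ are uniformly integrable.

\medskip\noindent 1. \emph{The Gaussian term.} We show that $\E|F^\flat|^{2s}\to s!$ for $s\le s_c$. It suffices to compute this moment for each limit law of $F$.

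For dyadic $I$ consider the random functions
$$F_I(y)=N^{-1/2}\sum_{k/N\in I}e(x\cdot\gamma(k)+y\cdot\gamma(k/N)),$$
and pass to a joint limit in law. The limit is stationary because $R\to\infty$. Orthogonality in $(x_1,x_2)$ gives \eqref{flat}. Theorem \ref{large}, applied to each subsum after a translation of $k$, shows that in the limit $\|F_I\|_p\lesssim|I|^{1/2}$ for all $p<2K$. So on almost every ergodic component, $F_I$ is a wave in $L^p$ with density $1_I$. Fix $p\in(2s,2K)$.

Let $1\le r\le s$. By Theorem \ref{rigid},
$$\E\,F_{I_1}\cdots F_{I_r}\overline{F_{I_{r+1}}\cdots F_{I_{2r}}}=0$$
for distinct dyadic intervals of length $\delta$. Adjacent intervals are allowed, by approximation in $L^p$. Sum over all such tuples. By inclusion-exclusion the sum is a polynomial in the power sums $p_{a,b}=\sum_IF_I^a\overline{F_I}^b$.

Let $\delta\to0$. Lemma \ref{wick} gives $p_{1,1}\to1$ and $p_{2,0}\to0$ in $L^2$, and both are bounded in $L^{p/2}$. If $a+b\ge3$, then $p_{a,b}\to0$ in $L^{p/(a+b)}$. We obtain
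$$\sum_{j=0}^r(-1)^j\binom rj^2j!\,\E|F|^{2r-2j}=0,\qquad1\le r\le s.$$
The unique solution of this recursion is $\E|F|^{2r}=r!$.

\medskip\noindent 2. \emph{The major arcs.} Let $Q=N^{Cc}$. Let $\mathfrak M$ be the set of $x$ in our domain such that $|x_j-a_j/q|\le QN^{-j}$ for all $j$, for some $q\le Q$ and some integers $a_j$. By Weyl's inequality in the form of \cite[Theorem 5.1]{Ba}, $F=F^\flat$ outside $\mathfrak M$ if $C=C(n)$ is large. If $c$ is small, the arcs are disjoint, $Q<R$, and $\beta>0$ forces $a_n=0$. On the arc around $a/q$, with $y_j=N^j(x_j-a_j/q)$,
$$S(x)=\frac Nq\sum_{k=1}^qe\Big(\frac{a\cdot\gamma(k)}q\Big)\int_0^1e(y\cdot\gamma(t))dt+O(Q^2).$$
Hence $\int_{\mathfrak M}|S|^{2s}=(\mathfrak S_s\mathfrak J_s+o(1))N^{2s-K}$ for $s\ge s_c$. Also $\P(\mathfrak M)\to0$.

\medskip\noindent 3. \emph{Conclusion.} If $s=s_c$, uniform integrability gives $\E|F^\flat|^{2s}1_{\mathfrak M}\to0$, and we add the two contributions. If $s>s_c$, then $\E|F^\flat|^{2s}\lesssim N^{(1-2c)(s-s_c)}$, which is negligible. If $s<s_c$, then $\E|F-F^\flat|^{2s}\to0$ by \eqref{tail}. \qed

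\section{A rigid extremizer}\label{s7}

From now on we assume that Theorem \ref{rigid} fails. Then $m\ge4$. Let
$$\Pi(z)=\operatorname{Re}\,z_1\cdots z_r\overline{z_{r+1}\cdots z_m}.$$
After a smooth partition of unity, we may assume that the intervals $I_1,\dots,I_m$ have mutual distances at least $\Delta$ and lengths at most $\Delta/4$. Call a tuple $F=(F_1,\dots,F_m)$ of waves on an ergodic system \emph{admissible} if $|F_i(\xi)|\le1_{I_i}(\xi)$. Some admissible tuple in $L^p$ has $\E\,\Pi(F)>0$.

\subsection{The variational problem}
Let $\Phi(z)=\Lambda\Pi(z)-(1+|z|^2)^{p/2}$, with $\Lambda$ so large that the supremum of $\E\,\Phi(F)$ over all admissible tuples is positive. A maximizing sequence satisfies \eqref{flat}, by \eqref{var}. Since $\Phi$ is continuous and bounded above, some ergodic component of a limit attains the supremum. Fix a maximizer $F$. It is nonzero and lies in $L^p$.

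Let $F',F''$ be maximizers on the same ergodic system, and let $v=F''-F'$. Their midpoint $F^0$ is admissible, so
$$0\le\E\int_{-1/2}^{1/2}(2-4|t|)\,\Phi''(F^0+tv)[v,v]\,dt.$$
Since $p>m$, there is $\psi\in C_c^\infty(\C^m)$ with $\Phi''[v,v]\le\Lambda\psi\Pi''[v,v]-|v|^2$. Therefore
\begin{equation}\label{stab}
\|v\|^2\le\la\Bs_{F',F''}v,v\ra:=\Lambda\,\E\int_{-1/2}^{1/2}(2-4|t|)\,(\psi\Pi'')(F^0+tv)[v,v]\,dt.
\end{equation}
We regard $\Bs_{F',F''}$ as a self-adjoint operator on the real Hilbert space of tuples of waves with $i$th entry supported on $I_i$. Its diagonal blocks vanish, because $\Pi$ is linear in each variable. Its coefficients are bounded Lipschitz functions of $(F',F'')$. By Lemma \ref{wick} and Bessel's inequality, its Hilbert--Schmidt norm is $O(1)$, and it depends on $(F',F'')\in L^2$ in a Lipschitz way. These bounds are uniform over all ergodic systems.

Write $\Bs_F=\Bs_{F,F}$. This operator commutes with conditional expectation onto any factor on which $F$ is measurable. Choose an ergodic system carrying $F$ on which $\Bs_F$ has as many eigenvalues $\lambda_1,\dots,\lambda_\ell>\frac12$ as possible. Let $V_1,\dots,V_\ell$ be orthonormal eigenvectors. Put $\bF=(F,V_1,\dots,V_\ell)$, and let $X$ be the factor generated by $\bF$. Let $\Pr$ be the orthogonal projection onto the span of the $V_j$. On every ergodic extension of $X$ we have
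\begin{equation}\label{gap}
\Bs_F\le\tfrac12\quad\text{on }\ker\Pr.
\end{equation}

A \emph{joining} will mean an invariant measure on $X\times X$ with the given marginals. For a function $H$ on $X$, we write $H$ and $H'$ for its copies in the two coordinates.

\begin{lem}\label{join}
There is $\epsilon_0>0$ such that the following hold for each ergodic joining. Here $\mathbf v=\bF'-\bF$, and $\mathbf v_i$ is the part of $\mathbf v$ supported on $I_i$.
\begin{enumerate}
\item[(a)] $\|\mathbf v_i\|\lesssim\sum_{j\ne i}\|\mathbf v_j\|$ for each $i$.
\item[(b)] If $\|\mathbf v\|\le\epsilon_0$, then $\|\mathbf v\|\lesssim\|\Pr\mathbf v\|$.
\item[(c)] If $\|\mathbf v\|\le\epsilon_0$, the joining is the graph of an automorphism of $X$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $v=F'-F$. Since the diagonal blocks vanish, \eqref{stab} gives $\|v\|\lesssim\sum_{j\ne i}\|v_j\|$. By \eqref{gap} it also gives
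$$\|v\|^2\le\tfrac12\|v\|^2+C\|\Pr v\|^2+C\|v\|^3.$$
The other entries of $\mathbf v$ satisfy
$$(\lambda_j-\Bs_F)(V_j'-V_j)=(\Bs_{F'}-\Bs_F)V_j'=O(\|v\|).$$
This proves (a) and (b).

For (c), take two copies $\bF',\bF''$ that are conditionally independent over the first coordinate. On almost every ergodic component, $(\bF,\bF')$ and $(\bF,\bF'')$ have the same law, so $\Pr(\bF''-\bF')=0$. By \eqref{stab} and \eqref{gap},
$$\|F''-F'\|^2\le(\tfrac12+C\epsilon_0)\|F''-F'\|^2,$$
so $F''=F'$. Then $V_j''-V_j'$ lies in $\ker\Pr$ and in the $\lambda_j$-eigenspace of $\Bs_{F'}$. It vanishes if $\frac12+C\epsilon_0<\lambda_j$. Thus $\bF'$ is a function of the first coordinate. The situation is symmetric, and (c) follows.
\end{proof}

\subsection{The symmetry group}
Let $G$ be the group of automorphisms of $X$ commuting with the action, viewed as unitary operators. Its topology is given by the metric $\|U\bF-U'\bF\|$.

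\begin{lem}\label{lie}
$G$ is a Lie group, the map $U\mapsto U\bF$ is $C^1$, and $A\mapsto\Pr A\bF$ is injective on the Lie algebra $\g$.
\end{lem}

\begin{proof}
Let $c(U)=\Pr(U\bF-\bF)$. Near the identity $|c(U)|\sim\|U\bF-\bF\|$, by Lemma \ref{join}(b). Since $\|U^{-1}V_j-V_j\|\lesssim|c(U)|$, we have
\begin{equation}\label{hom}
c(UU')=c(U)+c(U')+O(|c(U)||c(U')|).
\end{equation}
So $c$ is bi-Lipschitz on a small closed ball. The ball is complete by Lemma \ref{join}(c), hence compact. Also $|c(U^2)|\ge\frac32|c(U)|$ on this ball, so $G$ has no small subgroups. By the Gleason--Yamabe theorem \cite{Ta}, it is a Lie group.

Iterating \eqref{hom} gives $|c(e^{2^{-j}A})|\lesssim_A2^{-j}$. Hence $\bF$ is in the domain of each generator, which implies that the orbit map is $C^1$. Injectivity follows from Lemma \ref{join}(b).
\end{proof}

The group $G$ commutes with $\Xi$. So $\Hc$ is a direct integral over $\xi\in[0,1]$ of unitary representations $\pi_\xi$ of $G$, and $H(\xi)$ denotes the component of $H$. By a \emph{smooth wave} we mean a G\aa rding vector $\int f(U)\,UH\,dU$ with $f\in C_c^\infty(G)$. Define
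$$\g_j=\{A\in\g:\ \Xi A,\dots,\Xi^jA\in\g\},\qquad g_j=\dim\g_j,$$
where operators are compared on smooth waves. The two exponents mentioned earlier are
$$d_+=\sum_{b\ge1}b\,g_{b(n-1)},\qquad d_-=\sum_{j\ge1}g_j.$$

\begin{pr}\label{count}
We have $\g_{m-1}=0$ and $d_+<d_-$.
\end{pr}

\begin{proof}
Let $A\in\g_{m-1}$, and let $Z(H_1,\dots,H_m)$ be the expectation in Theorem \ref{rigid}. Let $H_i$ be smooth waves built from $L^p$ waves supported on $I_i$. Define distributions $\nu_i$, supported on $I_1\times\dots\times I_m$, by
$$\nu_i(\varphi_1\otimes\dots\otimes\varphi_m)=Z(\varphi_1(\Xi)H_1,\dots,\varphi_i(\Xi)AH_i,\dots,\varphi_m(\Xi)H_m)$$
for real $\varphi_l$. Since $Z$ is $G$-invariant, $\sum_i\xi_i^j\nu_i=0$ for $0\le j\le m-1$. The Vandermonde matrix has a smooth inverse near the support, so all $\nu_i$ vanish. By density, $Z$ is invariant under $e^{tA}$ in each variable separately.

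It follows that the midpoint of $F$ and $e^{tA}F$ has the same value of $\E\,\Pi$ as $F$. Strict convexity of $(1+|z|^2)^{p/2}$ forces $e^{tA}F=F$. So the commuting operators $A$ and $\Xi A$ kill $F$, and therefore preserve the span of the $V_j$. Diagonalize both on its complex span. Since $\Xi$ has no eigenvectors, all eigenvalues of $A$ vanish. Thus $A\bF=0$ and $A=0$.

Multiplication by $\Xi$ embeds $\g_{j+1}/\g_{j+2}$ in $\g_j/\g_{j+1}$. So $(g_j)$ is convex, and
$$g_j=\sum_{l=0}^{m-2}c_l(l+1-j)_+,\qquad c_l\ge0.$$
The translations show that $2\pi i\Xi\in\g_1$, so $c_l>0$ for some $l\ge1$. The coefficient of $c_l$ in $d_-$ is $l(l+1)/2$. Its coefficient in $d_+$ is zero if $l=0$. In general it is at most $(l+1)^3/(6(n-1)^2)$, because $\sum_{b\ge1}b(x-b)_+\le x^3/6$. This is less than $l(l+1)/2$ when $l+2+\frac1l<3(n-1)^2$, which holds for $1\le l\le m-2$.
\end{proof}

\section{An upper bound for the number of patterns}\label{s8}

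\begin{pr}\label{upper}
Let $\bH$ be a finite tuple of smooth waves, and let $\epsilon>0$. For arbitrarily large $R$ there is a measurable map $\omega\mapsto h_\omega\in L^2(B_R)$, taking at most $R^{d_++\epsilon}$ values, with $\E\|\bH_\omega-h_\omega\|_R^2\le\epsilon^2$.
\end{pr}

\begin{proof}
Fix a countable dense set of waves containing the entries of $\bF$, of $\bH$, and of $A\bF$ for $A$ in a basis of $\g$. We take it closed under $\Xi$ and under the countably many smooth cutoffs used below. Identify $\omega$ with the corresponding sequence of functions $H_\omega$. By the ergodic theorem and Egorov's theorem, there is a compact set $\Omega$, of measure as close to one as we wish, with the following property. For each rational ball $B$, the empirical measure of $T_y\omega$, $y\in RB$, and the average of each $|H_\omega|^4$ over $RB$ converge uniformly for $\omega\in\Omega$.

\medskip\noindent 1. \emph{Limits of pairs.} Take $R\to\infty$ along a sequence, and $\omega,\omega'\in\Omega$ depending on $R$. Along a subsequence, the distribution of $(z,T_{Rz}\omega,T_{Rz}\omega')$ under $dz$ converges locally to $dz\,\mu_z$, where almost every $\mu_z$ is a joining. Quadratic expressions converge as well, thanks to the $L^4$ bounds. We write $\la\cdot,\cdot\ra_z$ for the inner product of $L^2(\mu_z)$, and $\delta(z)=\|\bF'-\bF\|_z$.

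We claim that for almost every $z$, the inner products $\la H',\tilde H\ra$ are the same on almost all ergodic components of $\mu_z$. Let $u=H_{\omega'}\overline{\tilde H_\omega}$, and let $u_\rho$ be its smooth truncation to frequencies $|\zeta|\lesssim1/\rho$. Fix $\rho$, and split $H$ and $\tilde H$ into arcs of length $1/\rho$. Only products of neighboring arcs contribute to $u_\rho$. For the arc at $t_a$, such a product has spectrum in the sector
$$|\zeta|\sim|\zeta_1|,\qquad\zeta_2/\zeta_1=2t_a+O(1/\rho).$$
In the region $|\zeta|\gtrsim\rho/R$, the $1/R$-neighborhoods of these sectors have bounded overlap. Hence the mean square of $u_\rho-u_{R/\rho}$ on $RB$ has upper limit
$$\lesssim\sum_{|a-b|\lesssim1}\|H_a\|_4^2\|\tilde H_b\|_4^2\lesssim\max_a\|H_a\|^2\,\|\tilde H\|^2.$$
The functions $u_{R/\rho}(Rz)$ converge locally uniformly to a mollification of $\la H',\tilde H\ra_z$. Let $\rho\to\infty$. By the mean ergodic theorem, the conditional expectation of $H'\overline{\tilde H}$ on the invariant sets of $\mu_z$ is constant, as claimed.

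Consequently Lemma \ref{join}(a) applies to $\mu_z$. If $\delta(z)\le\epsilon_0$, all components are graphs of the same $U_z\in G$.

\medskip\noindent 2. \emph{Transport.} For any two functions with spectrum on the curve,
$$\partial_j(f\bar g)=\partial_1\sum_{a+b=j-1}(\Xi^af)\,\overline{\Xi^bg}.$$
In the limit we obtain, in the sense of distributions and for all waves,
\begin{equation}\label{transport}
\partial_j\la H',\tilde H\ra_z=j\,\partial_1\la\Xi^{j-1}H',\tilde H\ra_z.
\end{equation}
Thus cross-spectral densities at $\xi$ depend on $z$ only through $z\cdot\gamma'(\xi)$. In particular, the spectral density of $\bF'-\bF$ under $\mu_z$ has the form $W(z\cdot\gamma'(\xi),\xi)$, with $0\le W\le4|\bF(\xi)|^2$. Put
$$\Ec(S)=\int_0^1\int_{-S}^SW(t,\xi)\,dt\,d\xi.$$

Let $\xi_i\in I_i$. Since $n\ge3$, there is a set of $z$ of volume $\sim S^n$ for which
$$z\cdot\gamma'(\xi)=t-S(\xi-\xi_i)^2+O(cS),\qquad\tfrac12S\le t\le(1+\tfrac12\Delta^2)S,$$
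with $c$ small. For $\xi\in I_i$ these values cover $[S,(1+\Delta^2/4)S]$. On the other intervals they stay in $[-S,S]$. Square Lemma \ref{join}(a), and integrate it over this set and its negative. We find that $\Ec((1+\Delta^2/4)S)\lesssim\Ec(S)$. Hence, for each $S$,
\begin{equation}\label{doubling}
\int_{B_S}\delta^2+\Ec(S)\lesssim_S\Ec(\tfrac12)\lesssim\int_{B_1}\delta^2.
\end{equation}

\medskip\noindent 3. \emph{Linearization.} Consider a sequence of such limits with $\int_{B_1}\delta^2\lesssim\eta^2$, where $\eta\to0$. Fix $S$. For $\xi\ne\xi'$ and $z\in B_S$, the pair $(z\cdot\gamma'(\xi),z\cdot\gamma'(\xi'))$ has density $O(|\xi-\xi'|^{-1})$. We use this twice.

First, for each fixed $\epsilon_1>0$ the set $\{\delta>\epsilon_1\}\cap B_S$ has measure $O(\eta^4)$. Indeed, partition $[0,1]$ into intervals $J$ with $\int_J4|\bF(\xi)|^2\le\epsilon_1^2/10$, and let $\delta_J^2$ be the contribution of $J$ to $\delta^2$. Where $\delta>\epsilon_1$, two non-adjacent intervals have $\delta_J,\delta_{J'}\gtrsim_{\epsilon_1}1$. But $\int_{B_S}\delta_J^2\delta_{J'}^2\lesssim\eta^4$ by \eqref{doubling}.

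Let $\epsilon_1\to0$ slowly with $\eta$. Put $a_\eta(z)=\log U_z\in\g$ where $\delta(z)\le\epsilon_1$, and $a_\eta(z)=0$ elsewhere. Then $|a_\eta|\lesssim\delta$. If $H$ is a smooth wave or an entry of $\bF$, we get
\begin{equation}\label{lin}
\int_{B_S}\|H'-H-a_\eta(z)H\|_z^2\,dz=o(\eta^2).
\end{equation}

Second, the operator $f\mapsto\int f(z\cdot\gamma'(\xi),\xi)d\xi$ is compact from $L^2(\R\times[0,1])$ to $L^2(B_S)$. This is the averaging lemma of \cite{GLPS}: in the square of the norm, the region $|\xi-\xi'|>\sigma$ gives a Hilbert--Schmidt form, and the rest has norm $O(\sigma)$. The coordinates of $\Pr(\bF'-\bF)$ are such averages, with $|f|^2\le W|\bF(\xi)|^2$. By Cauchy--Schwarz, the set where $|\bF(\xi)|$ is large contributes an arbitrarily small multiple of $\eta$. It follows from \eqref{lin} and Lemma \ref{lie} that $a_\eta/\eta$ is precompact in $L^2_{loc}$.

By \eqref{transport} and \eqref{lin}, each limit point $a:\R^n\to\g$ solves
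$$\partial_ja=j\,\Xi^{j-1}\partial_1a,\qquad1\le j\le n.$$
For a smooth solution, the derivatives of order $b$ are nonzero multiples of $\Xi^l\partial_1^ba$, and every $0\le l\le b(n-1)$ occurs. So $\partial_1^ba\in\g_{b(n-1)}$, which is zero for large $b$. By mollification, all solutions are polynomials. Their homogeneous parts of degree $b$ lie in a space of dimension at most $g_{b(n-1)}$.

\medskip\noindent 4. \emph{Counting.} Let $d_R(\omega,\omega')$ be the root mean square of $\bF_\omega-\bF_{\omega'}$ on $B_R$. The previous steps prove the following, by contradiction. Fix $L$, then take $\eta$ small, then $R$ large. If $\omega,\omega'\in\Omega$ and $d_R(\omega,\omega')\le\eta$, there is a polynomial solution $a$ with $\sup_{B_1}|a|\le C\eta$ such that
$$\bF_{\omega'}(y)-\bF_\omega(y)-(a(y/R)\bF)_\omega(y)$$
has root mean square at most $\eta/4$ on $B_{LR}$. The constant $C$ does not depend on $L$.

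Fix $\omega$, and sort the $\omega'$ according to the degree $b$ part of $a$, with precision $c\eta L^{-b}$. This splits a subset of $\Omega$ with $d_R$-diameter at most $\eta$ into $C_1L^{d_+}$ sets with $d_{LR}$-diameter at most $\eta$. Here $C_1$ does not depend on $L$. We take $L$ large and iterate, starting from a finite cover. For arbitrarily large $R$, we cover $\Omega$ with fewer than $R^{d_++\epsilon}-1$ sets of $d_R$-diameter at most $\eta$.

Finally $\|\bH'-\bH\|_z\lesssim\delta(z)$. So for large $R$, the function $\bH_\omega$ varies by $O(\eta)$ in $\|\cdot\|_R$ on each of these sets. Let $h_\omega$ be a representative of $\bH_\omega$ on each set, and $h_\omega=0$ outside $\Omega$.
\end{proof}

\section{A lower bound, and the proof of Theorem \ref{rigid}}\label{s9}

We will show that Proposition \ref{upper} implies $d_-\le d_+$. This contradicts Proposition \ref{count}.

The idea is that if $B\in\g_j$, then $(\Xi-\xi_0)^jB$ shrinks by a factor $L^j$ each time an arc around $\xi_0$ shrinks by a factor $L$. Each scale should therefore reveal $d_-\log L$ units of information. The difficulty is that $d\pi_\xi(B)$ is only known to be measurable in $\xi$.

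\subsection{Splitting the Lie algebra}
Let $\af_1=\g$. If $\af_i\ne0$, consider sets of positive measure at each point of which $d\pi_\xi|_{\af_i}\ne0$. Choose such a set $E^i$ for which
$$\af_{i+1}=\{A\in\af_i:\ d\pi_\xi(A)=0\text{ a.e. on }E^i\}$$
has maximal dimension. Then $d\pi_\xi(A)\ne0$ almost everywhere on $E^i$, for each $A\in\af_i\setminus\af_{i+1}$. The process ends with the zero space, and $d_-=\sum_id_i$, where
$$d_i=\sum_{j\ge1}\dim\big((\af_i\cap\g_j)/(\af_{i+1}\cap\g_j)\big).$$

Let $\bH$ be a sufficiently long initial segment of a dense sequence of smooth waves, and write $|A|_\xi=|(A\bH)(\xi)|$. After shrinking the sets $E^i$, we may assume the following on each of them. The seminorm $|\cdot|_\xi$ has the same kernel as $d\pi_\xi$, we have $|\bH(\xi)|\lesssim1$, and $|(A^2\bH)(\xi)|\lesssim|A|_\xi^2$. Thus
\begin{equation}\label{taylor}
|(e^A\bH-\bH)(\xi)|\le|A|_\xi,\qquad|(e^A\bH-\bH-A\bH)(\xi)|\lesssim|A|_\xi^2.
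\end{equation}

\subsection{Symmetries that are visible at one scale}

\begin{lem}\label{code}
Fix $i$, a small $\sigma>0$, and a sufficiently large integer $L$. There are $\delta,c>0$ such that the following holds for all large $J$.

There are nested partitions of $E^i$, indexed by $0\le t\le J$. Each cell of level $t$ lies in an $L$-adic interval of length $L^{-t}$, and each such interval contains at most $2^t$ cells. Choose a cell of level $J$ with probability proportional to its measure. Let $\xi_0$ be a fixed point in it, and let $E_t$ be its ancestors. Then there are nonempty sets $S_0,\dots,S_{J-1}$ in the group generated by $\exp\af_i$, depending on this cell, with $|S_t|\le L^{O(1)}$, such that
\begin{enumerate}
\item[(i)] $|(U\bH-\bH)(\xi)|\le\delta L^{t+1}|\xi-\xi_0|$ for $U\in S_t$ and a.e. $\xi\in E_{t+1}$;
\item[(ii)] for distinct $U,U'\in S_t$, we have $|(U\bH-U'\bH)(\xi)|\ge10\delta$ on a subset of $E_t$ of measure at least $c|E_t|$;
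\item[(iii)] $\E\sum_t\log|S_t|\ge(d_i-O(\sigma))J\log L$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $d_i>0$. Let $\bfr$ be $\af_i\cap\g_1$ modulo $\af_{i+1}$. Put
$$P=\lceil d_i\log_2L\rceil,\qquad\mu=P^{-2},\qquad\rho=L^{2\sigma}.$$

\medskip\noindent 1. \emph{The partitions.} Let $E$ be a cell of level $t$, with normalized Lebesgue measure $\nu$. Start with $Y_0=E$. As long as possible, but at most $P$ times, choose $B_l\in\bfr$ with
$$\nu(Y_{l-1}\cap\{|B_l|_\xi>1\})\le\mu,\qquad\nu(Y_{l-1}\cap\{|B_l|_\xi>\rho\})\ge\mu^2,$$
and put $Y_l=Y_{l-1}\cap\{|B_l|_\xi\le1\}$. If we reach $l=P$, call $E$ \emph{wild} and put $E^*=Y_P$.

Otherwise call $E$ \emph{tame}, and let $Y$ be the last set. The set of $B$ with $\nu(Y\cap\{|B|_\xi>1\})\le\mu$ is a neighborhood of $0$. It is bounded, because each nonzero $B$ has $|B|_\xi>0$ almost everywhere. Choose a basis in this set whose determinant is at least half the largest possible. Let $\|B\|$ be the maximum norm of the coordinates in this basis. Obtain $E^*$ from $Y$ by removing the points where some basis vector has $|B|_\xi>\rho$. By tameness we remove a measure $O(\mu^2)$. Thus for all $B\ne0$
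\begin{equation}\label{tame}
\sup_{E^*}|B|_\xi\lesssim\rho\|B\|,\qquad\nu(E^*\cap\{|B|_\xi>\|B\|/3\})\ge\mu/2.
\end{equation}

In both cases $\nu(E^*)\ge1-O(1/P)$. The children of $E$ are the intersections of $E^*$ and of $E\setminus E^*$ with the $L$-adic intervals of the next level. We discard null sets.

\medskip\noindent 2. \emph{Most levels are good.} Let $\nu_t$ be normalized measure on $E_t$. Call $\xi$ \emph{near} if $|\xi-\xi_0|\le L^{-t-\sigma}$. Call $t$ \emph{good} if $\xi_0\in E_t^*$ and the near points have $\nu_t$-measure at most $L^{-\sigma/2}$. This is much less than $\mu^2$.

Let $\kappa_t$ be the relative entropy of the distribution of $\nu_t$ among the $L$ subintervals, with respect to the uniform distribution. The densities $f_t=L^t|E_t|\le1$ satisfy
$$\E\log f_{t+1}\ge\E\log f_t+\E\kappa_t-\log2.$$
Hence $\sum_t\E\kappa_t=O(J)$. The points $\xi_0$ for which the near set is too heavy lie in a fraction $O(L^{-\sigma/2})$ of the subintervals. By the entropy inequality, these have $\nu_t$-measure $O((\kappa_t+1)/(\sigma\log L))$. So the expected proportion of levels that are not good is less than $\sigma$. At those levels take $S_t=\{1\}$.

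\medskip\noindent 3. \emph{Good tame levels.} The images $\bfr_j$ of $(\Xi-\xi_0)^{j-1}(\af_i\cap\g_j)$, $j\ge1$, form a decreasing filtration of $\bfr$, and $\sum\dim\bfr_j=d_i$. Let $B=(\Xi-\xi_0)^{j-1}B_0\in\bfr_j$. Using \eqref{tame} at a point that is not near, we get $\|B_0\|\lesssim\rho L^{(t+\sigma)(j-1)}\|B\|$. Therefore
$$\sup_{E_{t+1}}|B|_\xi\lesssim\rho^2L^{-(j-1)(1-\sigma)}\|B\|.$$
Take a basis adapted to the filtration, orthonormal for a Euclidean norm comparable to $\|\cdot\|$. Form integer combinations, with coefficients up to $L^{j-C\sigma}$ for the basis vectors in $\bfr_j\setminus\bfr_{j+1}$. This gives $L^{d_i-O(\sigma)}$ elements $B$, with mutual distances $\gtrsim1$, that satisfy $|B|_\xi\le L^{1-2\sigma}$ on $E_{t+1}$. Let $S_t$ consist of the exponentials of
$$A=\delta L^{t+2\sigma}(\Xi-\xi_0)B.$$
Then (i) holds. By \eqref{tame}, two such elements satisfy $|A-A'|_\xi\gtrsim\delta L^\sigma$ on a subset of $E_t^*$ of $\nu_t$-measure at least $\mu/4$. Also $|A|_\xi\le\delta L^{O(1)}$ on $E_t^*$. So (ii) follows from \eqref{taylor}, if $\delta$ is small in terms of $L$.

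\medskip\noindent 4. \emph{Good wild levels.} Let $A_l=\delta P^{-1}L^t(\Xi-\xi_0)B_l$. Then $|A_l|_\xi\le\delta/P$ on $Y_l$. On the other hand, $|A_l|_\xi\ge100\delta$ on a subset of $Y_{l-1}$ of $\nu_t$-measure at least $\mu^2/2$.

For $\xi$ in this subset let $f(u)=|(e^{uA_l}\bH-\bH)(\xi)|$ and $u_0=50\delta/|A_l|_\xi\le\frac12$. By \eqref{taylor},
$$24\delta\le f(u_0)\le f(u)+f(u+u_0).$$
So $f\ge12\delta$ on a quarter of $[0,1]$. By Fubini's theorem there is $U_l=e^{u_lA_l}$, with $0\le u_l\le1$, that moves $\bH(\xi)$ by at least $12\delta$ on a subset of $Y_{l-1}$ of $\nu_t$-measure at least $\mu^2/8$. Let
$$S_t=\{U_P^{b_P}\cdots U_1^{b_1}:\ b\in\{0,1\}^P\}.$$
Property (i) follows by telescoping, since $E_{t+1}\subset Y_P$. For (ii), take the largest $l$ at which two words differ. On $Y_{l-1}$, the factors with smaller index move $\bH(\xi)$ by at most $\delta$ in total. Finally $|S_t|=2^P\ge L^{d_i}$. Together with Steps 2 and 3, this proves (iii).
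\end{proof}

\subsection{Recovering a symmetry from its pattern}
Fix $\sigma$ and $L$, and then a small $\epsilon$. Take $R$ and $h$ from Proposition \ref{upper}, and let $J=\lfloor\log R/\log(8L)\rfloor$. Apply Lemma \ref{code} independently for each $i$. List all the sets $S_t$ by increasing $i$, and for fixed $i$ by decreasing $t$. Choose $U_1,U_2,\dots$ independently and uniformly from the sets in this list, and let $U=U_1U_2\cdots$.

Let $\omega$ be an independent random point of $X$, and define $\tilde\omega$ by $f(\tilde\omega)=Uf(\omega)$. Since $U$ preserves the measure, $\tilde\omega$ has the same law as $\omega$, and is independent of the cells and of the $U_k$.

We claim that $U_k$ can be recovered from $h_{\tilde\omega}$, $\omega$, the cells and $U_1,\dots,U_{k-1}$, with probability of error $O_L(\epsilon)+o(1)$ as $R\to\infty$.

Let $U_k\in S_t$, $E=E_t$ and $V=U_1\cdots U_{k-1}$. The factors with larger $i$ act trivially on $E$. By (i) and telescoping,
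$$|(U\bH-VU_k\bH)(\xi)|\le\delta\sum_{t'<t}L^{t'+1-t}\le2\delta\quad\text{on }E.$$
For distinct $U',U''\in S_t$, let $Y\subset E$ be the set in (ii), and put
$$\phi=1_Y(\Xi)V(U'\bH-U''\bH),\qquad f=\tfrac12V(U'\bH+U''\bH).$$
Say that $U'$ beats $U''$ if $\operatorname{Re}\la h_{\tilde\omega}-f_\omega,\phi_\omega\ra_R>0$. Our guess is the element that beats all others. When $U'=U_k$ we have
$$\operatorname{Re}\la U\bH-f,\phi\ra\ge\tfrac12\|\phi\|^2-2\delta|Y|^{1/2}\|\phi\|\gtrsim_L|E|.$$
There are $O_L(1)$ competitors $U''$. So it suffices to show that each of the following two errors, divided by $|E|$, has expected modulus $O_L(\epsilon)+o(1)$. Recall that a cell is selected with probability $\sim|E|$, and that $|\phi(\xi)|\lesssim1_E(\xi)$.

The first error is $\la(U\bH-f)_\omega,\phi_\omega\ra_R-\la U\bH-f,\phi\ra$. Write $k_R(\xi,\xi')$ for the kernel in \eqref{var}. The expectation in question is
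$$\lesssim\sum_E\Big(\int_E\int k_R(\xi,\xi')|\bH(\xi')|^2d\xi'd\xi\Big)^{1/2}\lesssim\Big(\frac{(2L)^J}R\Big)^{1/2}=o(1).$$

The second error is $\la h_{\tilde\omega}-\bH_{\tilde\omega},\psi_{\tilde\omega}\ra_R$, where $\psi=U^{-1}\phi$. The random wave $\psi$ is independent of $\tilde\omega$, and $|\psi(\xi)|\lesssim1_E(\xi)$. Fix $\tilde\omega$, remove the absolute value by inserting unimodular factors, and apply Cauchy--Schwarz. Then average over $\tilde\omega$. This gives the bound
$$\epsilon\,\Big(\E\frac{|\la\psi_{\tilde\omega},\psi'_{\tilde\omega}\ra_R|}{|E||E'|}\Big)^{1/2},$$
where $(\psi',E')$ is an independent copy of $(\psi,E)$. By \eqref{var}, the last expectation is
$$\lesssim\sum_E|E|+\sum_{E,E'}\Big(\int_E\int_{E'}k_R\Big)^{1/2}.$$
There are $O((4L)^J)$ pairs of cells in equal or adjacent $L$-adic intervals. They contribute $O(((4L)^J/R)^{1/2})$. The other pairs are negligible, since $RL^{-J}$ is at least a fixed positive power of $R$. So the expectation is $O(1)$, and the claim is proved.

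\subsection{End of the proof}
Choose $\epsilon$ so small that each probability of error is at most $1/\log L$. The variable $h_{\tilde\omega}$ takes at most $R^{d_++\epsilon}$ values. The chain rule for mutual information, Fano's inequality and (iii) give
\begin{align*}
(d_++\epsilon)\log R&\ge\sum_kI(U_k;h_{\tilde\omega}\mid\omega,\text{cells},U_1,\dots,U_{k-1})\\
&\ge J\big((d_--O(\sigma))\log L-O(1)\big).
\end{align*}
Let $R\to\infty$, then $\epsilon\to0$, then $L\to\infty$, and finally $\sigma\to0$. We obtain $d_-\le d_+$, contrary to Proposition \ref{count}. This proves Theorem \ref{rigid}, and with it Theorem \ref{main}. \qed

\end{document}
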